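# MST with Near-Linear Messages Needs Ω(log log n) Rounds in the Congested Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

A sequence of works has reduced the round complexity of the minimum spanning tree (MST) problem in the congested clique to a constant. A second line of work computes an MST with only $\tilde O(n)$ messages, but far more slowly. It has remained open whether one algorithm can achieve both bounds.

We show that no algorithm can:

> *Computing an MST with near-linear message complexity takes $\Omega(\log\log n)$ rounds.*

More generally, every $R$-round algorithm sends $n^{1+2^{-O(R)}}$ messages, for $R$ up to a constant fraction of $\log\log n$. The bound is unconditional. It holds for arbitrary randomized algorithms, even when every vertex knows the names of its neighbors.

The proof is a round elimination argument for point-to-point communication with shared edges. Its invariant is that each vertex, on its own, cannot tell its important edges from its ordinary ones.

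## 1 Introduction

In the **congested clique**, each of $n$ vertices knows the weights of its incident edges. In every round, each vertex may send a separate $O(\log n)$-bit message to any other vertex. Algorithms are measured by their number of **rounds** and their total number of **messages**. We work in the standard KT1 version of the model, in which a vertex knows the name of the other endpoint of each incident edge.

MST has been the central problem of this model since Lotker, Patt-Shamir, Pavlov, and Peleg [LPPP05] solved it in $O(\log\log n)$ rounds. The bound was improved to $O(\log\log\log n)$ [HPP+15], to $O(\log^* n)$ [GP16], and finally to $O(1)$ [JN18], even deterministically [Now21]. These algorithms may use a large part of the $\Theta(n^2)$ links.

Far fewer messages suffice if one is willing to wait. Linear graph sketches [AGM12] lead to algorithms with $\tilde O(n)$ messages [KKT15, HPP+15], which take $O(\log^5 n)$ rounds in the congested clique [HPP+15]. Hegeman et al. asked whether this message bound is possible in sublogarithmic time. Pemmaraju and Sardeshmukh [PS16] obtained $O(\log^* n\cdot\log n/\log\log n)$ rounds, as the endpoint of a tradeoff with $O(\log^* n/\varepsilon)$ rounds and $\tilde O(n^{1+\varepsilon}/\varepsilon)$ messages.

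This left open whether the fastest algorithms can also be message-efficient. We prove that they cannot. None of the running times $O(1)$, $O(\log^* n)$ and $O(\log\log\log n)$ is achievable with $\tilde O(n)$ messages.

### 1.1 Our Contributions

> **Result 1.** For $1\le R\le(\log\log n)/120$, every randomized $R$-round MST algorithm in the congested clique sends $n^{1+2^{-O(R)}}$ messages. In particular, $n\cdot\mathrm{polylog}(n)$ messages require $\Omega(\log\log n)$ rounds, and $n^{1+\varepsilon}$ messages require $\Omega(\log(1/\varepsilon))$ rounds for fixed $\varepsilon>0$.

We are not aware of an earlier polynomially superlinear message lower bound for MST in this model, even for two rounds. The $\Omega(n^2)$ bound of [HPP+15] is for the KT0 model, where neighbors' names are unknown. Robinson [Rob23] showed that one-round algorithms need $\Omega(\log^3 n)$-bit links. Without a limit on messages, superconstant round lower bounds face a circuit complexity barrier [DKO14].

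Our proof uses only the total number of bits sent, so it also applies to links of larger bandwidth. With polylogarithmic bandwidth and shared randomness, connectivity and $(1+\varepsilon)$-approximate MST take $O(1)$ rounds and $\tilde O(n)$ bits, by sending the sketches of [AGM12] to one vertex. Result 1 separates exact MST from both problems.

We do not claim that $\log\log n$ is the optimal number of rounds. Also, our bound concerns finding the edges of an MST, and we do not prove it for computing only the weight.

**Our techniques.** The proof has three parts.

- **A chain of masks.** We hide an edge behind other edges at its endpoints, and hide those behind further edges. The chain ends at a few vertices shared by many instances.
- **Blindness.** The first-round messages reveal too much about the graph to be eliminated. We keep them, and show that each vertex's knowledge is distributed as if the important edges were absent.
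- **Hidden instances.** The hard instance occupies a few random vertices of a much larger graph. An algorithm therefore cannot concentrate its messages on it.

Several ingredients come from earlier work. Our masking lemma is a form of the chain rule argument for Augmented Index [MNSW98]. Hiding an edge between edges that can be cancelled and edges that act as noise goes back to Nelson and Yu [NY19]. Assadi, Kol, and Zhang nested such weight ranges to prove pass lower bounds for MST in dynamic streams [AKZ23], and developed round elimination with shared edges for maximal independent sets [AKZ22]. Our treatment of the shared vertices uses the conditioning argument from parallel repetition [Raz98].

Section 3 outlines the proof, Section 4 defines the hard distribution, and Section 5 proves the lower bound.

## 2 Preliminaries

**Notation.** Logarithms are base 2. The distance between two distributions is their total variation distance. Constants in $O(\cdot)$ are absolute, and $n$ is sufficiently large. Appendix A collects the information theory we use.

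**Communication model.** The input is a complete graph on the names $[n]$, with weights in $[n]$. The *view* of a vertex lists the weight of its edge to each other name. Local computation is unlimited, and shared randomness is allowed. At the end each vertex outputs some incident edges. The algorithm is correct if their union is an MST.

**Transcripts.** Fix a deterministic protocol, and let $\Pi$ be a possible transcript of its first few rounds. A view of $v$ is *consistent* with $\Pi$ if $v$, holding that view and receiving the messages in $\Pi$, sends exactly the messages that $\Pi$ attributes to it. This depends only on the messages to and from $v$, and not on those it receives in the last round of $\Pi$. Induction on the rounds gives the following.

**Fact 2.1.** *An input produces $\Pi$ if and only if all its views are consistent with $\Pi$. Moreover, fix the messages sent by a set $Z$ of vertices. For any input, at most one transcript with those messages is consistent with all views outside $Z$.*

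Let $\mathrm{len}(v)$ be the length of a prefix-free encoding of all messages to and from $v$, including their rounds and endpoints. Each message costs $O(\log n)$ bits. The entropy of these messages is at most $\mathbb E[\mathrm{len}(v)]$.

## 3 Technical Overview

A reduction from a game with few players cannot prove our result, since each player could send a minimum spanning forest of its own edges. We must treat the vertices as separate players, although every edge is known to two of them.

### 3.1 Hiding One Edge for One Round

Take two dense random clusters and a pair $xy$ between them that is a light edge with probability $1/2$. Sketches find this edge at once: summing them over a cluster cancels the internal edges. We add three layers to prevent this.

The vertex $x$ does not know its cluster, so $xy$ looks like any other incident edge. Suppose we withhold from an observer the pairs between $x$ and a few members of its cluster, called *guards*. Then a short message from $x$ says little about $xy$.

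The guards also see the withheld pairs, so their messages must be masked too. We give each guard random edges, called *pads*, to *ports* in a new cluster. This cluster hangs off the old one and creates no new route between $x$ and $y$.

The ports are masked by heavier edges, called *decoys*. A port has ordinary edges in many weight ranges and does not know which range holds its pad. It therefore cannot leave the decoys out of its message. The decoys are too heavy to affect whether $xy$ is in the MST.

All decoys end at a small set of *sinks*. Many copies of the construction share the same sinks, so the sinks' messages say little about a typical copy.

### 3.2 Hiding an Instance for Many Rounds

The masks can be identified in later rounds. To gain another round, we apply the construction to every important pair of the whole instance, including its pads and decoys. The size of the instance grows polynomially each time, which allows $\Omega(\log\log n)$ levels.

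We show that, after $\ell$ rounds, a vertex inside $\ell$ layers of protection still sees its important edges as ordinary ones. Its next message is then short, and the masking argument applies to its entire history.

To maintain this invariant, we compare an important pair at a vertex with an ordinary pair, called a *stand-in*, that receives the same protection. When both edges are absent, the vertex cannot tell the two partners apart, because it has received too few bits to learn who is in its cluster. This step uses the lack of broadcast. Inserting either edge then changes the vertex's knowledge in the same way.

## 4 The Hard Distribution

Fix integers $r\ge1$ and $m_0$, where $m_0$ exceeds a large constant. Put $m_i=m_{i-1}^{2500}$, and assume $m_r\le n^{1/200}$.

### 4.1 Skeletons

**Definition 4.1.** A *cluster* has a list of weights. It consists of a *center cell* and one *leaf cell* for each weight $c$ in the list. The center and this leaf are *$c$-mates*. The weights of the center are the whole list, and the only weight of the leaf is $c$.

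A *skeleton* consists of:

- a set of clusters, whose cells have positive *masses* summing to 1;
- a set of *roles*, each placed in a cell;
- a set of *slots*, each a pair of roles with a weight $c$ that belongs to both of their cells.

A slot is either *internal*, meaning that its cells are $c$-mates, or *crossing*, meaning that they lie in different clusters.

The skeleton $S_0$ has two clusters with list $\{1\}$, and its four cells have mass $1/4$. It has one role in each center, and one crossing slot between these roles.

**Construction of $S_i$.** Let $m=m_{i-1}$ and
$$t_0=m^{22},\qquad t_1=m^{110},\qquad t_2=m^{550},\qquad k=t_2^3 .$$
The weights of $S_i$ are the pairs in $[t_2]\times[m]$, identified with integers in lexicographic order. There is a *sink cluster* whose list contains all weights. Its center holds roles $z_1,\dots,z_{t_2}$, the *sinks*.

There are also $k$ *branches*. Let $a(j)\in[t_2]$ be congruent to $j$ modulo $t_2$. Branch $j$ is built as follows.

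1. Take a copy of $S_{i-1}$, replacing each weight $c$ by $(a(j),c)$.
2. For every role of the copy and every weight $c$ of its cell, add a *stand-in* in the $c$-mate cell. Join them by an internal slot.
3. For every role from steps 1 and 2 and every weight $c$ of its cell, add $t_0$ *guards* in the $c$-mate cell. Join each to that role by an internal *guard slot*.
4. For every cluster of the copy, add a *twin* cluster whose list contains all weights. For each guard, add $t_1$ *ports* in the center of the twin of its cluster. Join each port to the guard by a crossing slot, its *pad*, with the weight of the guard slot.
5. If a port's pad has weight $(a,c)$, join the port to $z_{a'}$ for every $a'>a$. Each such crossing slot is a *decoy* and has weight $(a',c)$.

The sink cluster has mass $1/3$. In each branch, the copy has total mass $1/(3k)$, in its original proportions, and the twins share another $1/(3k)$ equally. Every new cluster gives half its mass to the center and splits the rest equally among the leaves.

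By induction, $m_i$ bounds the numbers of roles, slots, clusters and weights of $S_i$, and the inverse mass of every cell. The largest count is that of the decoys, which is at most $2km^3t_0t_1t_2=2m^{2335}$.

We use two features of the construction. All crossing slots at a role are created at the same level as the role. Also, what later levels build on a cluster depends only on its weight list and the number of roles in each cell.

### 4.2 Input Graphs

**Distribution $\mu$.**

1. Take $Q=\lceil n^{1/20}\rceil$ disjoint copies of $S_r$. A cell of mass $w$ receives $\lfloor wn/Q\rfloor$ of the $n$ *positions*. Its roles occupy distinct positions, and its other positions are *spare*. Leftover positions belong to no cell.
2. Call each copy of $S_i$ in this nested structure a *block of level $i$*. Each block numbers its crossing slots $1,\dots,M$ in a fixed order and draws an independent uniform *threshold* $\theta\in\{-M,\dots,2M\}$. A crossing slot is *active* if, in every block containing it, its number is at most the threshold.
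3. Give an independent fair bit to every pair of positions in mate cells and to every crossing slot. A pair in $c$-mate cells with bit 1 gets weight $c$. An active crossing slot with bit 1 gets the weight of the slot. These are the *light* edges. All other pairs get weight $n$.
4. Assign the names $[n]$ to the positions by a uniformly random bijection.

Every cell has at least $n^{0.9}$ positions, at most $m_r$ of which are roles. Every vertex has at most $n/Q$ light edges.

A block is *full* if $\theta\ge M$ and *empty* if $\theta\le0$. Each event has probability at least $1/3$. Independently of the graph, choose a uniformly random *path* of nested blocks $C_r\supset\dots\supset C_0$. Define:

- $\mu_i^+$: the distribution conditioned on $C_r,\dots,C_i$ being full;
- $\mu_i^-$: the distribution conditioned on $C_r,\dots,C_{i+1}$ being full and $C_i$ being empty.

Under $\mu_i^-$, call a position *plain* if it has no crossing slot outside $C_i$. Spare positions, stand-ins and all roles of $C_i$ are plain. Permuting the plain positions of a cell preserves $\mu_i^-$.

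**Claim 4.2.** *If the slot of $C_0$ is a light edge, then it belongs to every MST.*

*Proof.* Call this slot $e$, and let $U_0$ be the cluster of one endpoint. Obtain $U_i$ from $U_{i-1}$ by adding the level-$i$ twins of its clusters. We show by induction that every other crossing slot of $C_i$ leaving $U_i$ is heavier than $e$.

For slots of $C_{i-1}$ this is the induction hypothesis. A pad joins a cluster to its twin, so it does not leave $U_i$. The decoys of this branch are heavier than all weights of $C_{i-1}$, and the slots of other branches do not touch $U_i$.

All other light edges lie within clusters. Thus $e$ is the unique lightest edge leaving $U_r$. ∎

## 5 The Lower Bound

**Theorem 1 (Formal version of Result 1).** *Let $n$ be sufficiently large and $1\le R\le(\log\log n)/120$. Suppose an $R$-round algorithm computes an MST with probability at least $2/3$ on every input. Then on some input it sends more than $n^{1+2^{-60R}}$ messages in expectation.*

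We prove two lemmas about any deterministic $r$-round protocol satisfying
$$\mathbb E_\mu\Big[\sum_v\mathrm{len}(v)\Big]\le\frac{n\,m_0}{24\cdot3^{2r+1}}.\tag{1}$$

**Records.** Let $v$ be a role of $C_i$. Its *level-$i$ record* consists of:

- its name and view;
- the messages to and from $v$ in the first $r-i$ rounds;
- the path down to $C_i$, and the thresholds of all blocks strictly inside $C_i$.

A slot of $C_i$ is *live* if it is internal, or if it is active when $C_r,\dots,C_i$ are full. The record determines which slots are live. We compare two experiments.

- **Real.** Under $\mu_i^+$, output the record of $v$ and, for each live slot of $C_i$ at $v$, the name of the other endpoint.
- **Reference.** Under $\mu_i^-$, output the record of $v$. For each such slot, of weight $c$, output the name of a distinct spare position in the $c$-mate cell of $v$.

**Lemma 5.1 (Blindness).** *For $1\le i\le r$ and every role $v$ of $C_i$, the two experiments are within distance $m_i^{-2}$.*

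**Hidden slots.** Fix a level $i\ge1$. Let $e=xy$ be either a crossing slot of $S_{i-1}$ or a stand-in slot. It occurs in every branch of $C_i$. In each branch, we *hide* the following slots:

1. the slot $e$;
2. for each $u\in\{x,y\}$, the first $s_u$ guard slots of $u$ that have the weight of $e$;
3. for each guard $g$ reached in step 2, its first $s_g$ pads;
4. all decoys of the ports reached in step 3.

The numbers $s_u\in\{0,\dots,t_0-1\}$ and $s_g\in\{0,\dots,t_1-1\}$ are independent and uniform. We draw $s_g$ for every guard.

Let $A$ consist of the path down to $C_i$, all names and thresholds, the numbers $s$, and all bits except the hidden ones. Let $J$ be the branch containing $C_{i-1}$. In branch $J$, let $\beta$ be the bit of $e$, and let $O_x,O_y$ be the bits hidden in step 2. Let $\Pi$ be the transcript of the first $r-i+1$ rounds.

**Lemma 5.2 (Switching).** *Let $1\le i\le r$ and $m=m_{i-1}$. Under $\mu_i^+$, the following resampling changes the law of $(A,\Pi,J,\beta,O_x,O_y)$ by $O(m^{-5})$.*

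*Keep $(A,\Pi,J)$ and draw $\beta$ uniformly. Then, independently for each $u\in\{x,y\}$, draw $O_u$ uniformly from the values that make the view of $u$ consistent with $\Pi$. If there is no such value, output a failure symbol.*

We prove the lemmas together, by downward induction on $i$. Section 5.3 derives Lemma 5.2 from Lemma 5.1 at the same level. Section 5.4 proves Lemma 5.1 at level $r$, and derives it at level $i-1$ from Lemma 5.2 at level $i$. We first deduce the theorem.

### 5.1 Proof of Theorem 1

Let $b=n^{2^{-60R}}$, so that $b\ge2^{\sqrt{\log n}}$. Suppose the algorithm sends at most $nb$ messages in expectation on every input.

Append three rounds. Every vertex tells vertex 1 how many edges it outputs. Vertex 1 tells everyone whether the total is at most $2n$. If it is, each vertex sends the weight of each of its output edges to the other endpoint. This adds at most $4n$ messages. Whenever the algorithm is correct, the transcript now determines an MST and its edge weights.

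Set $r=R+3$ and $m_0=\lfloor b^2\rfloor$. Then $m_r\le n^{1/200}$. By Markov's inequality, we can fix all random coins so that the error under $\mu_0^+$ is at most $2/5$ and the expected number of messages under $\mu$ is $O(nb)$. Condition (1) holds because $9^r\log n=o(b)$.

Apply Lemma 5.2 with $i=1$ and with $e$ the slot of $S_0$. Here $\Pi$ is the entire transcript. Conditioning $\mu_1^+$ on $C_0$ being full gives $\mu_0^+$. This event is determined by $(A,J)$ and has probability at least $1/3$. So, under $\mu_0^+$, no function of $(A,\Pi,J)$ predicts $\beta$ with probability greater than $1/2+O(m_0^{-5})$.

On the other hand, by Claim 4.2, $\beta=1$ exactly when the MST contains $xy$ as a light edge. The names of $x$ and $y$ are determined by $(A,J)$. The transcript therefore predicts $\beta$ with probability at least $3/5$, a contradiction. ∎

### 5.2 Two Consequences of Symmetry

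**Claim 5.3 (Budgets).** *Let $1\le i\le r$ and $m=m_{i-1}$. Under $\mu_i^-$:*

1. *every role $v$ of $C_i$ has $\mathbb E[\mathrm{len}(v)]\le m_r^2$;*
2. *every sink of $C_i$ has $\mathbb E[\mathrm{len}(v)]\le m$;*
3. *every role of the random branch $J$ has $\mathbb E[\mathrm{len}(v)]\le m^2$.*

*Proof.* Let $Q_i$ be the number of level-$i$ blocks, and let $\Lambda$ be the left side of (1). Suppose $v$ lies in a cell $X$ that has mass $w$ in $S_i$. Then $|X|\ge wn/(2\cdot3^rQ_i)$.

The block $C_i$ is uniform and independent of the graph, so $\mathbb E_\mu\sum_{u\in X}\mathrm{len}(u)\le\Lambda/Q_i$. Conditioning to obtain $\mu_i^-$ costs a factor of at most $3^{r+1}$. Under $\mu_i^-$, the role $v$ is interchangeable with each of at least $|X|/2$ spare positions. Hence
$$\mathbb E[\mathrm{len}(v)]\le\frac{4\cdot3^{2r+1}\Lambda}{nw}\le\frac{m_0}{6w}.$$

Item 1 follows from $w\ge1/m_i$, and item 2 from $w=1/6$. For item 3, averaging over $J$ divides the bound by $k$, and every cell of a branch that holds a role has $w\ge1/(6km)$. ∎

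**Claim 5.4 (Fresh names).** *Work under $\mu_i^-$, with $i\ge1$. Let $D$ consist of the record of a role $v$ of $C_i$ and the names of $O(m_r)$ listed positions. Let $p\ne v$ be an unlisted plain position in some cell. Conditioned on $vp$ not being light, the law of $(D,\mathrm{name}(p))$ is within $O(n^{-1/20})$ of the unconditioned law of $D$ with an independent uniform name appended.*

*Proof.* By symmetry, we may take $p$ to be uniform among the $N$ unlisted spare positions of its cell. Let $Y$ count those that are not light neighbors of $v$.

If the cell is not a mate of the cell of $v$, then $Y=N$ and the conditioning has no effect. Otherwise $Y$ is binomial, and the conditioning reweights the input by $2Y/N$, where $\mathbb E|2Y/N-1|\le N^{-1/2}$. So, up to error $O(N^{-1/2})$, we may draw the input without conditioning and then choose $p$ uniformly among these $Y$ positions. We may also assume $Y\ge L:=\lfloor\sqrt n\rfloor$.

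Choose distinct such positions $p_1,\dots,p_L$ at random. Condition on them, on the path and thresholds, and on the graph on positions. Condition also on the names of $v$, of its light neighbors, and of the listed positions. This determines all of $D$ except the messages. The remaining names are still assigned uniformly.

By Claim 5.3, the messages have entropy at most $m_r^2$. By the chain rule, for a uniform $j\in[L]$, they carry at most $m_r^2/L$ bits about $\mathrm{name}(p_j)$ given the names of $p_1,\dots,p_{j-1}$. By Pinsker's inequality, that name is on average within $m_r/\sqrt L$ of uniform on the unused names. Only $O(n/Q)$ names have been used. Finally, each pair $(D,\mathrm{name}(p_j))$ has the same law. ∎

### 5.3 Proof of Lemma 5.2

Assume Lemma 5.1 at level $i$. In branch $J$, say that $x$ and $y$ have *depth* 0, their guards for the weight of $e$ have depth 1, and the ports of these guards have depth 2. There are at most $2N_d$ vertices of depth $d$, where
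$$N_0=1,\qquad N_1=t_0,\qquad N_2=t_0t_1,\qquad\text{and}\qquad t_d=m^{22}N_d^4 .$$

Each such vertex $v$ has one *incoming* slot and some *outgoing* slots:

| Depth | Incoming slot | Outgoing slots |
|---|---|---|
| 0 | $e$ | its first $s_v$ guard slots with the weight of $e$ |
| 1 | its guard slot | its first $s_v$ pads |
| 2 | its pad | its decoys |

For $\gamma\in\{0,1\}$, let $Z_v(\gamma)$ count the settings of the outgoing bits that make the view of $v$ consistent with $\Pi$ when the incoming bit is $\gamma$. All other bits keep their actual values. The *imbalance* of $v$ is
$$\left|\frac{Z_v(1)}{Z_v(0)+Z_v(1)}-\frac12\right|.$$
A vertex of depth $d$ is *balanced* if its imbalance is at most $m^{-5}/N_d$.

**Claim 5.5.** *Under $\mu_i^+$, all these vertices are balanced with probability $1-O(m^{-5})$.*

*Proof.* The record of $v$ determines the messages it sends in round $r-i+1$. Its imbalance is therefore a function of its real experiment and the independent number $s_v$, where this is defined. By Lemma 5.1, we may evaluate the same function on the reference experiment, at a cost of $m_i^{-2}$ in probability.

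We show that the expected imbalance in the reference experiment is at most $2m/\sqrt{t_d}$. By Claim 5.3, the messages of $v$ have entropy at most $m^2$.

*Depths 0 and 1.* If $e$ is not live, then $x$ and $y$ have imbalance zero. Otherwise, and always at depth 1, the incoming and outgoing slots are replaced by pairs to spare positions of a single mate cell. These positions are interchangeable.

Take $t_d$ such pairs, with bits $B_1,\dots,B_{t_d}$. The bits are uniform and independent of the names and of the rest of the view. Regard pair $j=t_d-s_v$ as incoming and the later pairs as outgoing. Since $j$ is uniform, Lemma A.1 gives the bound.

*Depth 2.* Suppose the pad has weight $(a(J),c)$. For each $a\in[t_2]$, take a pair from $v$ to a spare position in the $(a,c)$-mate cell. In the reference experiment, pair $a(J)$ is incoming and the later pairs are outgoing. To apply Lemma A.1, we need $a(J)$ to be independent of the view and messages of $v$ and of the names in these pairs.

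Under $\mu_i^-$, all crossing slots of $C_i$ are inactive. Corresponding twins in different branches have the same weight list, cell sizes and numbers of roles. The structures built on them at higher levels are therefore isomorphic, and the crossing slots of those structures are all active. Exchanging two such twins, together with these structures, preserves the distribution of the graph. So the data of $v$ has the same law for every $J$. Since $a(J)$ is uniform, Lemma A.1 applies.

By Markov's inequality, a vertex of depth $d$ is unbalanced in the reference experiment with probability at most
$$\frac{2m}{\sqrt{t_d}}\cdot m^5N_d=\frac{2m^{-5}}{N_d}.$$
A union bound over the fewer than $m_i$ vertices finishes the proof. ∎

Next we remove the influence of the sinks. Given $(A,\Pi)$, let $\nu$ be the uniform distribution on the settings of all hidden bits that make every non-sink view consistent with $\Pi$. Here "sink" means a sink created at level $i$ in $C_i$. A non-sink is incident to hidden slots of at most one branch. Thus $\nu=\nu_1\times\dots\times\nu_k$ is a product over the branches.

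**Claim 5.6.** *The conditional law of the hidden bits of branch $J$, given $(A,\Pi,J)$, has expected distance $O(m^{-5})$ from $\nu_J$.*

*Proof.* Given $A$, the hidden bits are uniform. By Fact 2.1, their law given $(A,\Pi)$ is $\nu$ conditioned on the event $G$ that all sinks are consistent with $\Pi$.

Call $\Pi$ *short* if the messages sent by each sink have an encoding of at most $t_2m^6$ bits. This is a property of the sinks' records. By Claim 5.3, Markov's inequality and Lemma 5.1, $\Pi$ is short with probability $1-O(m^{-5})$. Among short transcripts, the sinks' messages take at most $2^L$ values, where $L=t_2^2m^6$.

Fix $A$, and let $q(\Pi)$ be the probability that uniform hidden bits make all non-sinks consistent with $\Pi$. Then
$$\Pr[\Pi\mid A]=q(\Pi)\,\nu(G).$$
By Fact 2.1, the values $q(\Pi)$ sum to at most 1 over transcripts with the same sink messages. Therefore
$$\Pr\big[\Pi\text{ is short and }\nu(G)<2^{-2L}\big]\le2^L\cdot2^{-2L}=2^{-L}.$$

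When $\nu(G)\ge2^{-2L}$, conditioning on $G$ has KL-divergence at most $2L$ from the product distribution $\nu$. The divergences of the $k$ marginals then sum to at most $2L$. Under $\mu_i^+$, the branch $J$ is uniform and independent of $(A,\Pi)$. By Pinsker's inequality, its marginal has expected distance at most $\sqrt{2L/k}\le m^{-5}$ from $\nu_J$. ∎

It remains to describe $\nu_J$ when all vertices are balanced. Put $\eta_d=2m^{-5}/N_d$. A balanced vertex of depth $d$ satisfies $Z_v(\gamma)=c_v(1\pm\eta_d)$ for both values of $\gamma$ and some $c_v>0$.

Once the sinks are ignored, the hidden slots of a branch form a tree rooted at $e$. We count consistent settings from the bottom up.

- Summing over the decoys of a port gives a factor $c_v(1\pm\eta_2)$, whatever the bit of its pad.
- Summing next over the hidden pads of a guard gives a constant times $(1\pm\eta_1)(1\pm\eta_2)^{t_1}$, whatever the bit of its guard slot.

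Hence the marginal of $\nu_J$ on $(\beta,O_x,O_y)$ is proportional to the indicator that $x$ and $y$ are consistent, up to a factor
$$(1\pm\eta_1)^{2t_0}(1\pm\eta_2)^{2t_0t_1}=1\pm O(m^{-5}).$$
The resampling in Lemma 5.2 has probability equal to the same indicator divided by $2Z_x(\beta)Z_y(\beta)$. This denominator is constant up to a factor $(1\pm\eta_0)^2$. The two laws are thus within $O(m^{-5})$. Together with Claims 5.5 and 5.6, this proves the lemma. ∎

### 5.4 Proof of Lemma 5.1

**Base case: $i=r$.** The record contains no messages. In both experiments, the listed pairs have independent fair bits. Given these bits and the number of unlisted light neighbors of each weight, all names are uniformly random and distinct.

For a weight with $q$ live crossing slots at $v$, the number of unlisted neighbors is $\mathrm{Bin}(N+q,1/2)$ in the real experiment and $\mathrm{Bin}(N,1/2)$ in the reference experiment. Here $N\ge n^{0.9}/2$. Summing over the weights, the distance is $O(m_rn^{-0.45})\le m_r^{-2}$.

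**Inductive step.** Assume Lemma 5.2 at a level $i\ge2$. Put $m=m_{i-1}$, and let $v$ be a role of $C_{i-1}$.

Let $\Omega$ consist of the level-$(i-1)$ record of $v$, the names of its partners in all slots of $C_{i-1}$, and the names of its level-$i$ guards. The messages in this record cover the same $r-i+1$ rounds as $\Pi$.

Define a random map $\Psi_c$ on such data, given an additional name $y$ that is not a light neighbor of $v$:

1. With probability $1/2$, give $vy$ weight $c$ in the view of $v$.
2. Draw $s$ uniformly from $\{0,\dots,t_0-1\}$.
3. Redraw the bits of the first $s$ guard slots of weight $c$ at $v$, uniformly among the values consistent with the messages of $v$.

Define the map arbitrarily when these steps are impossible. When $e$ is a live slot of weight $c$ at $v$, this is the resampling of Lemma 5.2 as seen by $v$. The map is the same whether $e$ is crossing or a stand-in slot.

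Lemma 5.2 also says that $\beta$ is nearly independent of $(A,\Pi,J)$. This gives the following consequence.

> **(∗)** Condition $\mu_i^+$ on an event of probability $p$ determined by $(A,J)$. Conditioning further on $\beta=0$, and then resampling, changes the law in Lemma 5.2 by $O(m^{-5}/p)$.

*Step 1: activating the slots one at a time.* Let $e_1,\dots,e_M$ be the crossing slots of $C_{i-1}$, where $M\le m$. For $0\le\theta\le M$, let $P_\theta$ be the law of $\Omega$ under $\mu_i^+$ when $C_{i-1}$ has threshold $\theta$. Each such threshold has probability $1/(3M+1)$. The laws $P_0$ and $P_M$ are those of $\Omega$ under $\mu_{i-1}^-$ and $\mu_{i-1}^+$, respectively.

Apply (∗) with $e=e_\theta$, conditioning on the threshold being $\theta$. Conditioning further on $\beta=0$ gives exactly $P_{\theta-1}$. There are three cases.

- If $e_\theta$ is not incident to $v$, then $\Omega$ is a function of $(A,\Pi,J)$, and resampling leaves it unchanged.
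- If $e_\theta$ is incident to $v$ but not live, then lower thresholds keep it inactive. The laws $P_\theta$ and $P_{\theta-1}$ agree on this event.
- If $e_\theta$ is incident to $v$ and live, then resampling applies $\Psi_c$ with the name of its other endpoint, where $c$ is its weight.

Each step has error $O(m^{-4})$. So $P_M$ is within $O(m^{-3})$ of the law obtained from $P_0$ by applying $\Psi$ to each live crossing slot at $v$, in order.

*Step 2: replacing crossing slots by ordinary pairs.* We now work under $\mu_{i-1}^-$. The partners of $v$ in crossing slots are plain and lie outside its cluster. By at most $m$ applications of Claim 5.4, we may replace their names by independent uniform names, with total error $O(mn^{-1/20})$.

We claim that each application of $\Psi_c$ replaces one of these uniform names by the name of a new spare position in the $c$-mate cell. At the same time, the record and the previously listed names keep their joint law under $\mu_{i-1}^-$.

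Suppose this holds for the earlier applications, and let $v'$ be the stand-in of $v$ for weight $c$. By Claim 5.4, appending a uniform name is within $O(n^{-1/20})$ of appending the name of $v'$ and conditioning on $vv'$ having bit 0.

Apply (∗) to the slot $vv'$ and the event that $C_{i-1}$ is empty. This event has probability at least $1/3$, and all listed names are part of $A$. It follows that $\Psi_c$ removes the conditioning on the bit, up to error $O(m^{-5})$. Since $v'$ is plain, we may exchange it for a new spare position. This proves the claim.

Finally, discard the names of the level-$i$ guards and of the partners in slots that are not live. The partners in internal slots of $C_{i-1}$ are plain, so they too may be exchanged for spare positions. The result is the reference experiment. Discarding the same names from $P_M$ gives the real experiment.

The total error is $O(m^{-3})+O(mn^{-1/20})\le m^{-2}$, since $m\le n^{1/200}$ and $m$ is large. This completes the induction and the proof of Theorem 1. ∎

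## Appendix A: Tools From Information Theory

We use the chain rule and the following standard facts (see [CT06] for background). Here $\mathbb D$ denotes KL-divergence.

- **Pinsker's inequality.** The distance between $P$ and $P'$ is at most $\sqrt{\mathbb D(P\|P')}$.
- **Conditioning.** For an event $G$, $\mathbb D\big(\nu(\cdot\mid G)\,\|\,\nu\big)=\log(1/\nu(G))$.
- **Marginals.** If $\nu=\prod_j\nu_j$ and $P$ has marginals $P_j$, then $\sum_j\mathbb D(P_j\|\nu_j)\le\mathbb D(P\|\nu)$.
- **Binomials.** The distance between $\mathrm{Bin}(N,1/2)$ and $\mathrm{Bin}(N+q,1/2)$ is $O(q/\sqrt N)$.

The next lemma allows the variable $T$ to depend on $B$ in any way. In our application, $T$ lists the messages to and from a vertex, and $F$ is the set of bit strings consistent with them.

**Lemma A.1 (Masking).** *Let $B\in\{0,1\}^t$ be uniform and independent of $\Gamma$, and suppose $H(T\mid\Gamma)\le h$. Let $F\subseteq\{0,1\}^t$ be a set determined by $(\Gamma,T)$ that always contains $B$. Among the strings in $F$ that begin with $B_1,\dots,B_{j-1}$, let $\phi_j$ be the fraction whose $j$-th bit is 1. Then*
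$$\frac1t\sum_{j=1}^t\mathbb E\,\big|\phi_j-\tfrac12\big|\le2\sqrt{h/t}.$$

*Proof.* Let $\rho_j=\Pr[B_j=1\mid\Gamma,T,B_1,\dots,B_{j-1}]$, and identify a probability with the corresponding Bernoulli distribution. By the chain rule,
$$\sum_j\mathbb E\,\mathbb D(\rho_j\|\tfrac12)=t-H(B\mid\Gamma,T)=I(B;T\mid\Gamma)\le h .$$
The numbers $\phi_j$ are the successive conditional probabilities of the uniform distribution on $F$. Hence
$$\sum_j\mathbb E\,\mathbb D(\rho_j\|\phi_j)=\mathbb E\log|F|-H(B\mid\Gamma,T)\le t-H(B\mid\Gamma,T)\le h .$$
By Pinsker's and Jensen's inequalities, the averages over $j$ of $\mathbb E|\rho_j-\tfrac12|$ and $\mathbb E|\rho_j-\phi_j|$ are each at most $\sqrt{h/t}$. The triangle inequality gives the claim. ∎
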